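\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\newcommand{\FI}{\mathsf{FI}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Diff}{\mathrm{Diff}_\partial}
\newcommand{\hAut}{\mathrm{hAut}_\partial}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Tor}{\mathcal T}

\begin{document}
\title{Homological stability for diffeomorphism groups of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove integral homological stability, in a linear range, for the spaces $B\Diff(P\times W_{g,1})$. Here $P$ is any closed connected manifold, $W_{g,1}$ is the punctured connected sum of $g$ copies of $S^n\times S^n$ with $n\geq2$, and the product has dimension at least $5$. In particular, the instability found by Konno and Lin in dimension $4$ disappears after multiplying by a closed manifold of positive dimension. We deduce this from representation stability for the homotopy groups of these diffeomorphism groups and for the homology of their Torelli subgroups. The proof combines the Blakers--Massey theorem, embedding calculus and a finiteness theory for solvable $\FI$-groups. It requires no hypothesis on $\pi_1P$.
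\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\subsection*{Homological stability and products}
Let $W_{g,1}$ be the connected sum of $g$ copies of $S^n\times S^n$ with an open disc removed. Extending diffeomorphisms by the identity defines maps $B\Diff(W_{g,1})\to B\Diff(W_{g+1,1})$, whose effect on homology depends on $n$:
\begin{enumerate}
\item for $n\geq3$ they are isomorphisms in a range of degrees growing linearly with $g$, by Galatius and Randal-Williams \cite{GRW};
\item for $n=2$ they fail to be isomorphisms for infinitely many $g$ in each positive degree, by Konno and Lin \cite{KL}.
\end{enumerate}
The first result has been extended to other products of spheres \cite{Pe}, to fundamental groups whose group ring has finite unitary stable rank \cite{Fr}, to twisted coefficients \cite{Kra} and to triads \cite{LN}. In each of these theorems the manifold is modified near a single point. Palmer \cite{Pa} treats sums along submanifolds, but only for diffeomorphisms that respect the decomposition into summands.

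We study whether stability survives taking the product with a closed manifold $P$. The inclusion $P\times W_{g,1}\subset P\times W_{g+1,1}$ modifies the manifold along a whole copy of $P$, and diffeomorphisms need not respect the product structure. To our knowledge the question was open for every $P$ of positive dimension. We answer it for all $P$ and all $n\geq2$.

\begin{thmalpha}\label{A}
Let $P$ be a closed connected smooth manifold and let $n\geq 2$, with $\dim P+2n\geq5$. There is a constant $C=C(P,n)$ such that
\[H_i(B\Diff(P\times W_{g,1});\Z)\longrightarrow H_i(B\Diff(P\times W_{g+1,1});\Z)\]
is an isomorphism whenever $g\geq C(i+1)$.
\end{thmalpha}

\begin{rmk}
The dimension hypothesis excludes only the case where $P$ is a point and $n=2$, in which the statement is false by \cite{KL}. Thus crossing the $4$-manifolds $W_{g,1}$ with a circle already restores stability. We do not compute $C$, and when $P$ is a point the range of \cite{GRW} is better than ours. We make no claim for $n=1$.
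\end{rmk}

We obtain Theorem \ref{A} from two representation stability results. Labelling the summands of $W_{g,1}$ by a finite set $S$ gives a manifold $W_S$, and the invariants of $\Diff(P\times W_S)$ become functors on the category $\FI$ of finite sets and injections. The \emph{Torelli group} $\Tor_S\subset\Diff(P\times W_S)$ consists of the diffeomorphisms acting trivially on $\pi_n(P\times W_S)/\pi_nP\cong H_n(W_S)$.

\begin{thmalpha}\label{B}
For $P$ and $n$ as in Theorem \ref{A}, there is a constant $C$ such that, for all $i\geq 0$, the $\FI$-module $S\mapsto H_i(B\Tor_S;\Z)$ is presented in degrees $\leq C(i+1)$.
\end{thmalpha}

The second result holds for general sums along $P$. Given a manifold $Y$ of dimension $\dim P+2n$ and an embedding $P\times D^{2n-1}\to\partial Y$, let $Y_S$ be obtained by gluing $P\times W_S$ to $Y$ along $P\times D^{2n-1}$.

\begin{thmalpha}\label{C}
Let $P$ and $n$ be as in Theorem \ref{A} and let $Y$ be compact and connected. There is a constant $C$ such that, for all $i\geq1$, the $\FI$-module $S\mapsto\pi_i\Diff(Y_S)$ is presented in degrees $\leq Ci$.
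\end{thmalpha}

The strategy of combining polynomial behaviour of homotopy groups with twisted stability for arithmetic groups is due to Berglund and Madsen \cite{BM}. They used it, as did Grey \cite{Gr}, for the rational homology of homotopy automorphisms and block diffeomorphisms. It was used integrally for automorphisms of wedges of spheres in \cite{MPP}, and Lindell and Saleh \cite{LS} proved rational representation stability for homotopy automorphisms of connected sums. We reach diffeomorphism groups through embedding calculus, following Kupers \cite{Ku}. For $n=2$ we also trade $2$-handles for $3$-handles, a device taken from Krannich and Kupers \cite{KK}. The use of the Blakers--Massey theorem to obtain linear bounds for $\FI$-modules of homotopy groups appears in the work of Gu\`es \cite{Gu} on configuration spaces.

The main difficulty is that, for general $\pi_1P$, the groups involved are not finitely generated. Noetherianity of $\FI$-modules then does not control subquotients, and we also have to deal with non-abelian groups and with sets of components. We replace finite generation by two conditions that can be checked separately: a polynomiality condition, which passes to subquotients, and a saturation condition, which passes to limits.

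\subsection*{Outline}
Section \ref{s1} develops the algebra. Section \ref{s2} shows how it behaves in fibre sequences and passes from homotopy groups to homology. In Section \ref{s3} we prove Theorem \ref{C}. In Section \ref{s4} we analyse the components of the Torelli group and prove Theorems \ref{B} and \ref{A}.

\subsection*{Conventions}
Throughout, $P$ and $n$ are as in Theorem \ref{A}, and $d=\dim P+2n$. Manifolds are smooth, with corners rounded, and $\Diff$ denotes diffeomorphisms equal to the identity near the boundary. A map is $k$-connected if its homotopy fibres are $(k-1)$-connected.

An $\FI$-module is a functor from $\FI$ to abelian groups, with no finiteness assumption. A statement holds \emph{in large degrees} if it holds at all sufficiently large finite sets. An \emph{$\FI$-space} is a functor from $\FI$ to the pointed homotopy category. In a fibre sequence, tower or cube of $\FI$-spaces, each injection is required to be represented by a strict map of diagrams. The associated long exact sequences and spectral sequences are then functors on $\FI$.

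\section{$\FI$-modules and $\FI$-groups}\label{s1}
\subsection{Stable degree and local degree}
A module $A$ over the symmetric group on $m$ letters gives an \emph{induced} $\FI$-module $S\mapsto\bigoplus_{T\subset S,\,|T|=m}A_T$. A module is \emph{semi-induced} if it has a finite filtration with induced quotients, and \emph{free} if it is a sum of modules $\Z[\FI([m],-)]$. An \emph{$\FI^\sharp$-module} is a functor on finite sets and partial injections. It is a sum of induced modules, and the inducing module in degree $m$ is the intersection of the kernels of the $m$ maps forgetting a point \cite[Theorem 4.1.5]{CEF}.

Let $t_j(V)$ be the top degree of the $j$-th $\FI$-homology of $V$. We call $V$ \emph{coherent} if it is presented in finite degrees, that is, if $t_0(V)$ and $t_1(V)$ are finite. Finitely generated modules are coherent \cite{CEFN}.

Put $(\Sigma V)_S=V_{S\sqcup *}$ and $\Delta V=\operatorname{coker}(V\to\Sigma V)$. The \emph{stable degree} $\delta(V)$ is the least $r\geq-1$ such that $\Delta^{r+1}V$ is torsion, or $\infty$ if there is none. Since $\Delta$ is exact modulo torsion modules, the condition $\delta\leq D$ passes to submodules, quotients and extensions. If $V$ is coherent, then $\Sigma^aV$ is semi-induced exactly when $a$ exceeds an integer $h(V)\geq -1$, the \emph{local degree}. In that case $t_0(\Sigma^aV)=\delta(\Sigma^aV)=\delta(V)$. See \cite[\S2]{CMNR} for these facts.

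\begin{defn}
For $D\geq0$, let $\cP_D$ be the class of coherent $\FI$-modules with $\delta\leq D$ and $h\leq2D$.
\end{defn}

The next statement collects \cite[Propositions 3.1--3.3]{CMNR} and \cite[Theorem A]{CE}.

\begin{thm}\label{known}
\begin{enumerate}
\item The class $\cP_D$ is closed under kernels, cokernels and extensions.
\item If $t_0(V),t_1(V)\leq D$, then $V\in\cP_D$.
\item If $V\in\cP_D$, then $t_0(V)\leq3D+1$, $t_1(V)\leq5D+2$, and $t_j(V)\leq8D+2+j$ for all $j$.
\end{enumerate}
\end{thm}

A module vanishing in degrees $>e$ lies in $\cP_e$. Hence a module that agrees in degrees $>e$ with a member of $\cP_D$ lies in $\cP_{\max(D,e)}$. We use this without further mention.

\begin{lem}\label{tensor}
Let $L$ be an $\FI^\sharp$-module of free abelian groups generated in degrees $\leq e$. If $V\in\cP_D$, then $L\otimes V\in\cP_{D+e}$.
\end{lem}
\begin{proof}
The functor $L\otimes-$ is exact. It takes a module induced from degree $m$ to an $\FI^\sharp$-module generated in degrees $\leq e+m$. Applying it to a presentation of $V$ shows that $L\otimes V$ is coherent. For $a=2D+1$ we have $\Sigma^a(L\otimes V)=\Sigma^aL\otimes\Sigma^aV$. The first factor satisfies the same hypotheses as $L$, and the second is semi-induced and generated in degrees $\leq D$. The product is therefore semi-induced and generated in degrees $\leq D+e$.
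\end{proof}

The following estimate does not deteriorate with the number of pages. A sharper estimate of this kind, due to Bahran, is stated and used in \cite[\S2]{Gu}.

\begin{lem}\label{ss}
Consider a convergent spectral sequence of $\FI$-modules with finitely many nonzero terms in each total degree. Let $E_t$ be the sum of the terms of total degree $t$ on the initial page. If $E_{t-1},E_t,E_{t+1}\in\cP_D$, then the abutment in degree $t$ lies in $\cP_D$.
\end{lem}
\begin{proof}
Let $B^r_s\subset Z^r_s\subset E_s$ be the boundaries and cycles. The $r$-th differential induces a map $Z^r_s\to E_{s-1}/B^r_{s-1}$ with kernel $Z^{r+1}_s$ and image $B^{r+1}_{s-1}/B^r_{s-1}$. By induction on $r$, both $Z^r_s$ and $B^r_{s-1}$ lie in $\cP_D$ for $s=t,t+1$. So does $Z^r_t/B^r_t$, and for large $r$ this is the associated graded of a finite filtration of the abutment.
\end{proof}

The proof applies equally to the homotopy spectral sequence of a finite tower of fibrations when $t\geq3$.

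\subsection{Saturation}
We now view finite sets as subsets of $\mathbb N$. Let $\fS^S$ be the group of finitary permutations of $\mathbb N$ fixing $S$ pointwise. For an $\FI$-set $X$, put
\[X_\infty=\operatorname{colim}_{S\subset\mathbb N}X_S,\qquad X^+_S=(X_\infty)^{\fS^S}.\]
Then $X^+$ is an $\FI$-set with $(X^+)_\infty=X_\infty$. The functor $X\mapsto X^+$ is left exact and commutes with directed unions.

\begin{defn}
An $\FI$-set $X$ is \emph{saturated at $S$} if $X_S\to X_S^+$ is bijective. A pointed $\FI$-set is \emph{separated at $S$} if only the base point of $X_S$ maps to the base point of $X_\infty$.

An $\FI$-group $N$ \emph{has descent at $S$} if the following holds. Let $E$ be an $N_\infty$-torsor with a compatible action of $\fS^S$, in which every point is fixed by some $\fS^T$ with $T$ finite. Then $E$ has an $\fS^S$-fixed point.
\end{defn}

Saturation at $S$ passes to extensions of $\FI$-groups, by left exactness. So does descent: if $N'$ is normal in $N$, first find a fixed point of $E/N'_\infty$, then a fixed point in its preimage. For $\FI$-modules, results close to the next lemma go back to Djament \cite{Dj}.

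\begin{lem}\label{sat}
\begin{enumerate}
\item A semi-induced module is saturated and has descent at every $S$. A module in $\cP_D$ has both properties when $|S|>2D$.
\item If $V$ is any $\FI$-module with $\delta(V)\leq D$, then $V^+\in\cP_{5D+2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The second sentence follows from the first by shifting, and for the first we may assume $V$ induced. Then $V_\infty$ is a direct sum indexed by subsets $A\subset\mathbb N$ of a fixed size. If $A\not\subset S$, then $A$ has infinite $\fS^S$-orbit. This proves saturation.

For descent, let $x\in E$ be fixed by $\fS^T$ with $T\supsetneq S$. Choose $a\in T\setminus S$ and put $T'=T\setminus\{a\}$. It suffices to find a point fixed by $\fS^{T'}$. For $b\notin T'$, let $x_b$ be the image of $x$ under any element of $\fS^{T'}$ taking $a$ to $b$. For $b\neq c$ the difference $u(b,c)=x_b-x_c$ lies in $V_{T'\cup\{b,c\}}$. Write
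\[u(b,c)=u_\varnothing+u_b+u_c+u_{bc}\]
according to the intersection of the indexing set $A$ with $\{b,c\}$. By equivariance, $u_\varnothing$ is independent of $(b,c)$, and $v_b:=u_b$ is independent of $c$. The identity $u(b,c)+u(c,b')=u(b,b')$ gives $u_\varnothing=0$ and $u_{bc}=0$. The identity $u(c,b)=-u(b,c)$ gives $u_c=-v_c$. Hence $x_b-v_b$ is independent of $b$, and so it is fixed by $\fS^{T'}$.

(2) Let $U\subset V$ be finitely generated. Choose a semi-induced shift $I^0$ of $U$, and a semi-induced shift $I^1$ of $\operatorname{coker}(U\to I^0)$. Both lie in $\cP_D$, and $0\to U_\infty\to I^0_\infty\to I^1_\infty$ is exact. By (1), $U^+=\ker(I^0\to I^1)$, which lies in $\cP_D$. Thus $t_0(U^+),t_1(U^+)\leq5D+2$. The module $V^+$ is the directed union of the $U^+$, and $\FI$-homology commutes with directed colimits. The same bounds therefore hold for $V^+$.
\end{proof}

\begin{lem}\label{deriv}
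Let $N$ be an $\FI$-group. Suppose that for all $|S|\geq e$ the map $N_S\to N_{S\sqcup*}$ is injective and the pointed $\FI$-set of cosets $\Sigma N/N$ is separated at $S$. Then $N$ is saturated at every $S$ with $|S|\geq e$.
\end{lem}
\begin{proof}
Injectivity of $N_S\to N_\infty$ is clear. Let $x\in N_T$ be fixed by $\fS^S$ in $N_\infty$, with $T\supsetneq S$. Choose $a\in T\setminus S$ and $b\notin T$, and put $T'=T\setminus\{a\}$. Then $x=(a\,b)x$ lies in $N_{T'\cup\{b\}}$. Taking $a$ as the extra point, the class of $x$ in $(\Sigma N/N)_{T'}$ becomes trivial in $(\Sigma N/N)_{T'\cup\{b\}}$. It is therefore trivial, so $x\in N_{T'}$. Repeating this gives $x\in N_S$.
\end{proof}

\subsection{Tame $\FI$-groups}
\begin{defn}
An $\FI$-group is \emph{polynomial} if it has a finite subnormal series of $\FI$-subgroups whose quotients are abelian of finite stable degree. It is \emph{tame} if it is polynomial and saturated in large degrees.
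\end{defn}

Polynomial groups are closed under subgroups, quotients and extensions.

\begin{lem}\label{tame}
\begin{enumerate}
\item An $\FI$-module is tame if and only if it is coherent.
\item A polynomial group has descent in large degrees.
\item Kernels and images of homomorphisms of tame groups are tame. So are extensions of tame groups, and quotients of tame groups by tame normal subgroups.
\item Let $N$ be tame. For large $e$, the subgroup $N_{\geq e}$, equal to $N$ in degrees $\geq e$ and trivial below, has a finite subnormal series with coherent abelian quotients.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Lemma \ref{sat}. Descent depends only on $N_\infty$, so Lemma \ref{sat} also gives (2) for modules of finite stable degree. The general case of (2) follows by taking extensions.

Let $1\to N'\to N\to N''\to1$ be an exact sequence of polynomial groups. Apply (2) to the fibres of $N_\infty\to N''_\infty$. This shows that $1\to N'^+\to N^+\to N''^+\to1$ is exact in large degrees. The statement about quotients follows. Those about kernels and extensions follow from left exactness, and images are quotients by kernels.

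For (4), let $(N_j)$ be a series as in the definition. The quotient $N_j^+/N_{j+1}^+$ embeds in the coherent module $(N_j/N_{j+1})^+$ and equals it in large degrees, so it is coherent. Truncate the series $(N_j^+)$ at a degree from which $N=N^+$.
\end{proof}

By (4), in large degrees a tame group $N_S$ is generated by the images of the $N_T$ with $T\subsetneq S$.

\section{Stability of homotopy groups versus stability of homology}\label{s2}
Kupers and Miller \cite{KM} showed that finite generation over $\FI$ passes between cohomology and dual homotopy groups of simply connected co$\FI$-spaces. Gu\`es \cite{Gu} derived linear bounds for dual homotopy groups from the cartesianity of cubes. We need linear bounds for homology, allowing infinitely generated groups and a fundamental group that need not act nilpotently.

\begin{defn}
An $\FI$-space $X$ is \emph{tame} if $\pi_iX$ is tame for all $i\geq1$ and $\pi_0X$ is separated in large degrees. It is \emph{controlled} if moreover there is $c$ such that $\pi_iX\in\cP_{ci}$ for all $i\geq2$.
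\end{defn}

\begin{prop}\label{fib}
Let $F\to E\to B$ be a fibre sequence of $\FI$-spaces.
\begin{enumerate}
\item If $F$ and $B$ are tame, so is $E$.
\item If $E$ and $B$ are tame, so is $F$.
\end{enumerate}
Both statements also hold for controlled spaces.
\end{prop}

\begin{thm}\label{homology}
If $X$ is a connected controlled $\FI$-space, there is a constant $C$ such that $H_t(X;\Z)\in\cP_{C(t+1)}$ for all $t$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{fib}]
Let $J\subset\pi_1B$ be the image of $\pi_1E$. It is also the stabiliser of the base point of $\pi_0F$. In case (2), $J$ is tame by Lemma \ref{tame}(3). In case (1), separatedness of $\pi_0F$ shows that, for large $S$, an element of $\pi_1B_S$ whose image lies in $J_\infty$ lies in $J_S$. So $J$ is again tame. The long exact sequence and Lemma \ref{tame}(3) now show that all homotopy groups in positive degrees are tame. In the controlled case, Theorem \ref{known}(1) gives the linear bound for $i\geq3$, and $\pi_2$ is coherent by Lemma \ref{tame}(1).

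It remains to treat $\pi_0$. Let $S$ be large. In case (1), suppose $x\in\pi_0E_S$ becomes trivial in $\pi_0E_\infty$. Its image in $\pi_0B_S$ is trivial, so it comes from some $y\in\pi_0F_S$. The set of $\gamma\in\pi_1B_\infty$ with $\gamma\cdot*=y$ in $\pi_0F_\infty$ is an $\fS^S$-invariant $J_\infty$-torsor. By descent for $J$ and saturation of $\pi_1B$, it contains some $\gamma\in\pi_1B_S$. Then $\gamma^{-1}y\in\pi_0F_S$ is trivial by separatedness. It maps to $x$, so $x$ is trivial.

In case (2), suppose $y\in\pi_0F_S$ becomes trivial in $\pi_0F_\infty$. Its image in $\pi_0E_S$ is trivial, so $y=\gamma\cdot*$ with $\gamma\in\pi_1B_S$. The image of $\gamma$ lies in $J_\infty$. Since $J$ and $\pi_1B$ are saturated at $S$, we get $\gamma\in J_S$, and $y$ is trivial.
\end{proof}

To prove Theorem \ref{homology}, we say that a connected $\FI$-space $X$ has \emph{type $(c,a)$} if
\[H_q(X;V)\in\cP_{D+cq+a}\]
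for all $q$ and $D$ and all $V\in\cP_D$ with a compatible action of $\pi_1X$. If the fibre and base of a fibration have types $(c,a)$ and $(c,b)$, then the total space has type $(c,a+b+c)$. This follows from Lemma \ref{ss}, applied to the Serre spectral sequence. In particular,
\begin{equation}\label{layers}
\text{an iterated fibration with $l$ layers of type $(c,c)$ has type $(c,(2l-1)c)$.}
\end{equation}

\begin{lem}\label{EM}
Let $m\geq1$ and $A\in\cP_{cm}$, and put $e=8c+2$. Then $K(A,m)$ has type $(3e,3e)$.
\end{lem}
\begin{proof}
First let $R$ be a free module generated in degrees $\leq em$, with its natural basis $\mathcal B$. Choose a CW-complex $K(\Z,m)$ with one $0$-cell and no other cells below dimension $m$, taking the circle when $m=1$. The weak product of copies of it indexed by $\mathcal B_S$ is a model for $K(R_S,m)$. Its cellular chain group $L_q$ is an $\FI^\sharp$-module of free abelian groups. A $q$-cell involves at most $q/m$ factors, so $L_q$ is generated in degrees $\leq eq$. The homology with coefficients in $V$ is computed by a complex of $\FI$-modules with terms $L_q\otimes V$. For $m=1$ this is the Koszul complex, with differential built from the operators $b-1$ for $b\in\mathcal B$. By Lemma \ref{tensor}, $K(R,m)$ has type $(e,e)$.

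Now choose a free resolution $R_\bullet\to A$, covering each syzygy by generators of degree at most its $t_0$. The long exact sequence in $\FI$-homology shows that $R_j$ is generated in degrees at most
\[\max_{i\leq j}t_i(A)\leq8cm+2+j\leq e(m+j).\]
Let $X_t$ correspond, under the Dold--Kan equivalence, to the complex $R_t\to\dots\to R_0$ with $R_j$ in degree $m+j$. The map $X_t\to K(A,m)$ is $(m+t)$-connected, so it is an isomorphism on $H_t(-;V)$. The space $X_t$ is an iterated fibration whose $t+1$ layers $K(R_j,m+j)$ have type $(e,e)$. By \eqref{layers}, $H_t(K(A,m);V)\in\cP_{D+e(3t+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homology}]
Let $N=\pi_1X$. By Lemma \ref{tame}(4), Lemma \ref{EM} and \eqref{layers}, the space $B(N_{\geq e})$ has some finite type when $e$ is large. Its homology with any coefficients agrees with that of $BN$ in degrees $\geq e$, so $BN$ has some finite type too. By Lemma \ref{EM}, there is therefore a single $c'$ such that every $K(\pi_mX,m)$, $m\geq1$, has type $(c',c')$. For $t\geq1$, the group $H_t(X)$ agrees with $H_t$ of the $t$-th Postnikov section, which has $t$ layers. By \eqref{layers} it lies in $\cP_{3c't}$.
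\end{proof}

\section{Diffeomorphism groups and the Blakers--Massey theorem}\label{s3}
\subsection{The $\FI$-structure}\label{model}
Let $U=D^{2n-1}$, and let $Y$ be a connected $d$-manifold with an embedding $P\times U\to\partial Y$. Choose disjoint round discs in the interior of $U$, labelled by $S$. Along each disc attach the standard pair of $n$-handles that turns $D^{2n}$ into $W_{1,1}$, and multiply by $P$. This produces $Y_S$. Discarding some discs gives a submanifold, and moving the discs gives diffeomorphisms supported near $P\times U$ and the handles.

The spaces of labelled configurations of discs are simply connected, because $2n-1\geq3$. So the spaces and diagrams constructed below from $Y_S$, using inclusions and extension by the identity, are $\FI$-spaces and diagrams of $\FI$-spaces.

We write $M_S=P\times W_S$ for the case $Y=P\times D^{2n}$. Moving discs induces on $\partial W_S\cong S^{2n-1}$ a diffeomorphism isotopic to the identity. A permutation of $S$ therefore acts on $\Diff(M_S)$, up to homotopy, as conjugation by $\mathrm{id}_P\times\sigma$. Here $\sigma\in\Diff(W_S)$ permutes the hyperbolic summands of $H_n(W_S)$; compare \cite{Kra}.

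\begin{lem}\label{handles}
Adding one label amounts to attaching handles with indices between $n$ and $d-2$. If $n=2$, we may arrange that exactly two of them have index $2$ and that these come first. These two can be cancelled by two $3$-handles, attached near the product of $P$ with the disc.
\end{lem}
\begin{proof}
Multiply the two $n$-handles by a handle decomposition of $P$ with a single $0$-handle. For $n=2$, the two $2$-handles are attached along $\{x\}\times C_1$ and $\{x\}\times C_2$, where $C_1\cup C_2$ is the $0$-framed Hopf link. Since $\dim P\geq1$, we can isotope these circles to $\{x_1\}\times C_1$ and $\{x_2\}\times C_2$ with $x_1\neq x_2$. They now bound disjoint discs compatible with their framings. The handles are thus trivially attached, and each is cancelled by a $3$-handle.
\end{proof}

\subsection{Cartesianity of the cube of collapse maps}
We use the following form of the Blakers--Massey theorem \cite[Theorem 2.3]{Go2}. If the $r$ initial maps of a strongly cocartesian $r$-cube are $k$-connected, then its total homotopy fibre is $r(k-1)$-connected.

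\begin{lem}\label{BMlem}
For any $Y$ as above, compact or not, $\pi_mY_S\in\cP_m$ for all $m\geq2$.
\end{lem}
\begin{proof}
Up to natural homotopy equivalence, $Y_S=Y\cup_P(P\times V_S)$, where $V_S=\bigvee_S(S^n\vee S^n)$. Collapsing wedge summands makes this a functor of partial injections. So $\pi_mY_S$ is an $\FI^\sharp$-module.

Consider the cube $T\mapsto Y_{S\setminus T}$ of collapse maps. It is strongly cocartesian. Each initial map is a retraction of an $(n-1)$-connected inclusion, and hence is $n$-connected. The total fibre is therefore $|S|(n-1)$-connected. The inclusions split the cube, so $\pi_m$ of the total fibre is the intersection of the kernels of the maps $\pi_mY_S\to\pi_mY_{S\setminus\{s\}}$. This intersection vanishes for $|S|\geq m$. Thus $\pi_mY_S$ is a sum of modules induced from degrees $<m$.
\end{proof}

\subsection{Attaching a handle}
Let $Y$ be compact and let $D^q\subset Y$ be a neatly embedded disc, disjoint from $P\times U$, with $2\leq q\leq d-3$. We write $\Emb_\partial(D^q,Y_S)$ for the space of embeddings that agree with the given one near the boundary. Embedding calculus \cite{We,GW,GK} provides a tower $\Emb_\partial(D^q,Y_S)\to T_r\to T_{r-1}\to\cdots$, natural in $Y_S$, with the following properties.
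\begin{enumerate}
\item The map to $T_r$ is $(r(d-q-2)+1-q)$-connected.
\item The first stage $L_1:=T_1$ is $\Omega^q$ of the bundle of $q$-frames in $TY_S$.
\item For $r\geq2$, the fibre $L_r$ of $T_r\to T_{r-1}$ is a space of relative sections of a fibration over a finite CW pair of dimension $\leq rq$. This pair is given by the compactified space of unordered configurations of $r$ points in $D^q$. The fibre $F_r$ of the fibration is the total fibre of the cube $J\mapsto\Emb(J,Y_S)$, for $J\subset\{1,\dots,r\}$.
\end{enumerate}
See \cite[Corollary 2.5 and \S5]{GW} and \cite[\S\S9--10]{We}. The space $F_r$ is $(r-1)(d-2)$-connected \cite[Example 6.2.9]{MV}, and in particular simply connected.

\begin{prop}\label{emb}
The $\FI$-space $S\mapsto\Emb_\partial(D^q,Y_S)$ is controlled.
\end{prop}
\begin{proof}
By the Fadell--Neuwirth fibrations, $F_r$ is the total fibre of an $(r-1)$-cube of manifolds obtained from $Y_S$ by removing finitely many points of $Y$. Lemma \ref{BMlem} applies to each of them. If two $\FI$-spaces have $\pi_m\in\cP_{m+b}$ for all $m\geq2$, then the fibre of a map between them has $\pi_m\in\cP_{m+b+1}$ for all $m\geq2$. Taking fibres $r-1$ times gives $\pi_mF_r\in\cP_{m+r}$. Likewise, the frame bundle has constant fibre, so its $\pi_m$ lies in $\cP_{m+1}$ for $m\geq2$.

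Filtering the base by skeleta writes $L_r$, for $r\geq 2$, as a finite tower whose layers are finite products of spaces $\Omega^jF_r$ with $j\leq rq$. These layers and $L_1$ have coherent homotopy groups in all degrees, including $\pi_0$. By Proposition \ref{fib}, all $L_r$ and $T_r$ are tame. By property (1), $\pi_i$ of the embedding space agrees with $\pi_iT_{i+q}$ for every $S$ and every $i\geq 0$. So the embedding space is tame.

Lemma \ref{ss} gives $\pi_mL_r\in\cP_{m+1+r(q+1)}$ for $m\geq3$. A second application gives $\pi_iT_r\in\cP_{i+2+r(q+1)}$ for $i\geq4$. With $r=i+q$ this bound is linear in $i$. The groups $\pi_2$ and $\pi_3$ are coherent, so they only affect the constant.
\end{proof}

All the layers in this proof have abelian fundamental groups. The same tower therefore shows that
\begin{equation}\label{solv}
\pi_1\Emb_\partial(D^q,Y)\text{ is solvable for any compact $Y$ with }2\leq q\leq\dim Y-3.
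\end{equation}

Call a map of $\FI$-spaces \emph{controlled} if its homotopy fibre over the base point is controlled. By Proposition \ref{fib}, if $v$ is controlled, then $u$ is controlled if and only if $vu$ is.

\begin{prop}\label{attach}
Let $Y'$ be obtained from $Y$ by attaching a handle of index $p$ away from $P\times U$, with $3\leq p\leq d-2$. Then $B\Diff(Y_S)\to B\Diff(Y'_S)$ is controlled.
\end{prop}
\begin{proof}
Put $q=d-p$. By isotopy extension, the fibre is a union of components of the space of embeddings of the handle $D^p\times D^q$ in $Y'_S$ that are fixed near $D^p\times\partial D^q$. Restriction to the cocore maps this space to $\Emb_\partial(D^q,Y'_S)$. The homotopy fibre of the restriction is $\Omega^qO(p)$, which is independent of $S$. Apply Propositions \ref{emb} and \ref{fib}.
\end{proof}

\subsection{Homotopy groups of diffeomorphism groups}
Theorem \ref{C} follows from Theorem \ref{known}(3) and the next result.

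\begin{thm}\label{homotopy}
Let $Y$ be compact and put $G_S=\Diff(Y_S)$. There is $c$ such that $\pi_iG\in\cP_{ci}$ for all $i\geq1$. Moreover, the $\FI$-group $\pi_0G$ is saturated in large degrees.
\end{thm}
\begin{proof}
We first show that $BG\to B\Sigma G$ is controlled. Fix the disc carrying the extra label and confine the other discs to a smaller copy of $U$. For $n\geq3$, the claim follows from Lemma \ref{handles} and Proposition \ref{attach}.

For $n=2$, let $Y'$ be $Y$ with the two $2$-handles attached, and let $Y''$ be $Y'$ with the cancelling $3$-handles attached. In
\[B\Diff(Y_S)\longrightarrow B\Diff(Y'_S)\longrightarrow B\Diff(Y''_S)\]
the second map is controlled. The composite is an equivalence, since it only adds a collar. Hence the first map is controlled. The remaining handles, from $Y'_S$ to $Y_{S\sqcup*}$, have index at least $3$. This proves the claim.

Thus $X=\Sigma G/G$ is controlled. Let $K_i$ be the kernel of $\pi_iG\to\Sigma\pi_iG$, for $i\geq0$. By the long exact sequence, $K_i$ is a quotient of $\pi_{i+1}X$. Every non-bijective injection acts trivially on $K_i$, so $K_i$ vanishes above the degree in which $\pi_{i+1}X$ is generated. This degree is finite for $i=0$ by Lemma \ref{tame}(4), and at most linear in $i$ by Theorem \ref{known}(3).

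For $i\geq1$ we have $\Delta\pi_iG=\ker(\pi_iX\to K_{i-1})$, which equals $\pi_iX$ above a degree linear in $i$. For $i=1$ it is a tame module, hence coherent. So there is $c_1$ with $\Delta\pi_iG\in\cP_{c_1i}$ for all $i\geq1$, and in particular $\delta(\pi_iG)\leq c_1i+1$. By Lemmas \ref{sat}(1) and \ref{deriv}, $\pi_iG$ agrees with $(\pi_iG)^+$ above a degree linear in $i$. Lemma \ref{sat}(2) now gives the first assertion.

Finally, $K_0$ vanishes in large degrees, and $\Sigma\pi_0G/\pi_0G=\pi_0X$ is separated in large degrees. Lemma \ref{deriv} gives the second assertion.
\end{proof}

\section{The Torelli group and homological stability}\label{s4}
\subsection{The arithmetic quotient}
Let $H_S=H_n(W_S)\cong\Z^{2S}$, with its hyperbolic intersection form. For $|S|=g$, let $\Lambda_S=\Lambda_g$ be $O_{g,g}(\Z)$ if $n$ is even, and $Sp_{2g}(\Z)$ if $n=3,7$. For other odd $n$, let it be the subgroup of $Sp_{2g}(\Z)$ preserving the standard quadratic refinement modulo $2$. Every element of $\Lambda_S$ is induced by an element of $\Diff(W_S)$, by \cite{Kre} for $n\geq3$ and \cite{Wa64} for $n=2$.

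A homotopy automorphism $f$ of $M_S$ relative to the boundary is the identity on $\pi_*P\subset\pi_*M_S$. It therefore induces an automorphism $\rho(f)$ of $\pi_nM_S/\pi_nP=H_S$.

\begin{lem}
The automorphism $\rho(f)$ lies in $\Lambda_S$. Hence $\rho\colon\Diff(M_S)\to\Lambda_S$ is a surjection with kernel $\Tor_S$.
\end{lem}
\begin{proof}
The automorphism is induced by the composite $\phi\colon W_S\to M_S\xrightarrow{f}M_S\to W_S$. This map is the identity on the boundary, so it has degree one and preserves the intersection form. It also fixes the boundary class $\sum[a_i,b_i]\in\pi_{2n-1}W_S$, where $(a_i,b_i)$ is the hyperbolic basis.

Let $n\neq3,7$ be odd, so that $[\iota_n,\iota_n]$ has order $2$. Project to the wedge summand of $W_S$ corresponding to a coordinate function $\alpha\colon H_S\to\Z$. This shows that $\sum\alpha(\phi_*a_i)\alpha(\phi_*b_i)$ is even. So $\phi^*$ preserves the quadratic refinement on a basis of the dual module, and hence everywhere.
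\end{proof}

\subsection{Components of the Torelli group}
Put $\Gamma_S=\pi_0\Diff(M_S)$ and $N_S=\pi_0\Tor_S$.

\begin{prop}\label{torelli}
The $\FI$-group $N$ is tame.
\end{prop}

The group $\Gamma$ is saturated in large degrees by Theorem \ref{homotopy}, and $\Lambda$ has injective transition maps. So $N$ is saturated in large degrees, and it remains to show that it is polynomial. Let $N_2\subset N_1\subset N$ consist of the classes that are concordant, respectively homotopic, to the identity relative to the boundary. We treat $N/N_1$, $N_1/N_2$ and $N_2$ in turn.

We will use twice the cofibre sequence
\begin{equation}\label{cof}
V_S\longrightarrow W_S/\partial W_S\longrightarrow S^{2n},
\end{equation}
which is natural for the collapse maps associated with inclusions of sets. The first lemma is an argument in the style of Dror and Zabrodsky \cite{DZ}.

\begin{lem}
The kernel $A$ of $\rho\colon\pi_0\hAut(M_S)\to\Lambda_S$ is polynomial. Hence so is its subgroup $N/N_1$.
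\end{lem}
\begin{proof}
For $f\in A$ and $x\in H_S\subset\pi_nM_S$, write $f_*x=x+u_f(x)$ with $u_f(x)\in\pi_nP$. Then $f\mapsto u_f$ is a natural homomorphism to $\operatorname{Hom}(H_S,\pi_nP)$, a module of stable degree $\leq1$. Let $A^1$ be its kernel. Since $W_S$ is homotopy equivalent to a wedge of $n$-spheres, $A^1$ acts trivially on $\pi_*M_S=\pi_*P\times\pi_*W_S$.

Write $M=M_S$, and let $p_j\colon M\to M[j]$ be the functorial Postnikov sections. Let $A^j\subset A^1$ consist of those $f$ with $p_jf\simeq p_j$ relative to $\partial M$. These are normal $\FI$-subgroups. For $j=1$ this recovers $A^1$, since $\partial M$ is connected. Also $A^d$ is trivial, since $\dim M=d$.

Let $j\geq2$ and $f\in A^{j-1}$. A homotopy $h\colon p_{j-1}f\simeq p_{j-1}$ relative to $\partial M$ determines a difference class
\[\omega(f,h)\in H^j(M,\partial M;\pi_jM),\]
with local coefficients. Given another pair $(f',h')$, apply the self-map of the Postnikov tower induced by $f$ to $h'$, and concatenate with $h$. This gives a homotopy for $ff'$ with difference class $f_*\omega(f',h')+\omega(f,h)$, and $f_*$ is the identity. So the difference classes form a submonoid of the cohomology group.

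If $\omega(f,h)=\omega(f',h')$, then $p_jf\simeq p_jf'$ relative to $\partial M$, so $f$ and $f'$ agree modulo $A^j$. The submonoid therefore maps homomorphically onto $A^{j-1}/A^j$, and this map extends to the subgroup it generates. The construction is compatible with extension by the identity. Thus $A^{j-1}/A^j$ is a subquotient of the $\FI$-module $H^j(M_S,\partial M_S;\pi_jM_S)$.

By \eqref{cof}, this module is the middle term of an exact sequence
\[H^{j-2n}(P;\pi_jM_S)\to H^j(M_S,\partial M_S;\pi_jM_S)\to\Z^{2S}\otimes H^{j-n}(P;\pi_jM_S).\]
Since $P$ is a finite complex, the outer terms have finite stable degree by Lemmas \ref{BMlem} and \ref{tensor}.
\end{proof}

\begin{lem}
The $\FI$-group $N_1/N_2$ is polynomial.
\end{lem}
\begin{proof}
Since $d\geq5$, the $s$-cobordism theorem shows that $N_1/N_2$ is a quotient of the simple structure group $\mathcal S_\partial(M_S\times I)$. Surgery theory \cite[Chapters 10 and 17A]{Wa} gives an exact sequence of groups
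\[L^s_{d+2}(\Z[\pi_1P],w_1)\longrightarrow\mathcal S_\partial(M_S\times I)\longrightarrow[S^1\wedge(M_S/\partial M_S),G/O].\]
All of this is natural under extension by the identity. The left-hand term is a constant $\FI$-module. We have $M_S/\partial M_S=P_+\wedge(W_S/\partial W_S)$. By \eqref{cof}, the right-hand term is the middle term of an exact sequence whose outer terms are the constant module $[S^{2n+1}\wedge P_+,G/O]$ and $\Z^{2S}\otimes[S^{n+1}\wedge P_+,G/O]$. It therefore has stable degree $\leq1$.
\end{proof}

Let $\mathcal C(Y)$ be the group of concordances of $Y$ relative to the boundary. Let $\CE(Q,Y)$ be the space of concordance embeddings of a neat compact submanifold $Q$. If $Y'$ is obtained from $Y$ by attaching handles with cocores $Q$, isotopy extension gives a fibre sequence $\mathcal C(Y)\to\mathcal C(Y')\to\CE(Q,Y')$. We use two facts about disjoint submanifolds $Q,Q'$ of codimension at least $3$.
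\begin{enumerate}
\item The space $\CE(Q,Y)$ is connected, by Hudson's theorem \cite{Hu}.
\item The map $\CE(Q,Y\setminus Q')\to\CE(Q,Y)$ is $2$-connected, by Morlet's disjunction lemma in the form proved by Goodwillie \cite{Go1}. Hence $\pi_1\CE(Q\sqcup Q',Y)\cong\pi_1\CE(Q,Y)\times\pi_1\CE(Q',Y)$.
\end{enumerate}

\begin{lem}
The $\FI$-group $N_2$ is polynomial.
\end{lem}
\begin{proof}
By definition, $N_2$ is the image of $\pi_0\mathcal C(M_S)\to\Gamma_S$. The group $\Gamma_\varnothing=\pi_0\Diff(P\times D^{2n})$ is abelian, by the Eckmann--Hilton argument. If $n\geq3$, then $\pi_0\mathcal C(M_\varnothing)\to\pi_0\mathcal C(M_S)$ is surjective by fact (1) and Lemma \ref{handles}. So $N_2$ is a subquotient of the constant module $\Gamma_\varnothing$.

Let $n=2$. Let $E_S\subset M_S$ be the union of $M_\varnothing$ and the two $2$-handles of each label. Let $E'_S\cong M_\varnothing$ be obtained from $E_S$ by attaching all the cancelling $3$-handles. By fact (1), $\pi_0\mathcal C(E_S)$ surjects onto $\pi_0\mathcal C(M_S)$. The composite $\mathcal C(M_\varnothing)\to\mathcal C(E_S)\to\mathcal C(E'_S)$ is an equivalence, so
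\[\pi_0\mathcal C(E_S)=R_S\rtimes\pi_0\mathcal C(M_\varnothing),\qquad R_S=\pi_1\CE(Q_S,E'_S),\]
where $Q_S$ is the union of the cocores of the $3$-handles. The second factor again contributes a subquotient of $\Gamma_\varnothing$. It remains to show that $R$ is polynomial.

By fact (2), $R_S\cong\prod_{s\in S}R_{\{s\}}$, where the $s$-th projection cancels the $2$-handles of all the other labels. Under this isomorphism, extension by the identity is the inclusion of factors. For a single cocore $D^{d-3}$ there is a fibre sequence
\[\Emb_\partial(D^{d-3}\times I,E'_{\{s\}}\times I)\to\CE(D^{d-3},E'_{\{s\}})\to\Emb_\partial(D^{d-3},E'_{\{s\}}).\]
Together with \eqref{solv} and fact (2), it shows that $R_{\{s\}}$ is solvable. The derived series of $R$ is therefore finite, and its quotients are induced from degree $1$.
\end{proof}

This completes the proof of Proposition \ref{torelli}.

\subsection{Stability of the Torelli homology and of the moduli spaces}
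\begin{proof}[Proof of Theorem \ref{B}]
The $\FI$-space $B\Tor$ is connected. Its fundamental group is tame by Proposition \ref{torelli}. For $i\geq2$ we have $\pi_iB\Tor_S=\pi_{i-1}\Diff(M_S)$, so $B\Tor$ is controlled by Theorem \ref{homotopy}. By Theorem \ref{homology}, there is $C_1$ with
\begin{equation}\label{torbound}
H_q(B\Tor;\Z)\in\cP_{C_1(q+1)}\quad\text{for all }q.
\end{equation}
Now apply Theorem \ref{known}(3).
\end{proof}

A \emph{coefficient system} for the groups $\Lambda_g$ is a sequence of $\Lambda_g$-modules $F_g$ with equivariant maps $F_g\to F_{g+1}$, such that the complementary block $\Lambda_k\subset\Lambda_{g+k}$ acts trivially on the image of $F_g$ in $F_{g+k}$. Restricting to block permutations gives an underlying $\FI$-module. The system has \emph{degree $\leq r$ at $e$} if the kernel of $\Delta^jF\to\Sigma\Delta^jF$ vanishes in degrees $\geq e-j$ for $0\leq j\leq r$, and $\Delta^{r+1}F$ vanishes in degrees $\geq e-r-1$.

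The groups $\Lambda_g$ are the hyperbolic unitary groups of $\Z$ for the three possible form parameters. The twisted stability theorem of Randal-Williams and Wahl therefore applies. We need only the following weak form.

\begin{thm}[{\cite[Theorem 4.20 and \S5.4]{RWW}}]\label{twisted}
There is a constant $c_0$ such that, for every coefficient system $F$ of degree $\leq r$ at $e$, the map $H_p(\Lambda_g;F_g)\to H_p(\Lambda_{g+1};F_{g+1})$ is an isomorphism for $g\geq c_0(p+r+e+1)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
Write $M_g$ and $\Tor_g$ when $S=\{1,\dots,g\}$. Fix $q$ and put $F_g=H_q(B\Tor_g;\Z)$, with the conjugation action of $\Lambda_g$.

Each element of the block $\Lambda_k\subset\Lambda_{g+k}$ is realised by a diffeomorphism $\mathrm{id}_P\times\varphi$, with $\varphi$ supported in a copy of $W_{k,1}$ containing the last $k$ pairs of handles. The inclusion $M_g\to M_{g+k}$ is isotopic to an embedding disjoint from $P\times W_{k,1}$. So $\Lambda_k$ acts trivially on the image of $F_g$, and $F$ is a coefficient system. By \S\ref{model}, its underlying $\FI$-module is the one in \eqref{torbound}.

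Put $D=C_1(q+1)$. Then $\Sigma^{2D+1}F$ is semi-induced and generated in degrees $\leq D$. A semi-induced module injects into its shift, and $\Delta$ takes it to a semi-induced module generated one degree lower. Since $\Delta$ commutes with $\Sigma$, the system $F$ has degree $\leq D$ at $3D+2$.

Stabilisation induces a map between the Serre spectral sequences
\[E^2_{p,q}=H_p(\Lambda_g;H_q(B\Tor_g;\Z))\Longrightarrow H_{p+q}(B\Diff(M_g);\Z)\]
for $g$ and $g+1$. By Theorem \ref{twisted}, there is $C$ such that this map is an isomorphism on $E^2_{p,q}$ for all $p+q\leq i+1$ as soon as $g\geq C(i+1)$. It is then an isomorphism on the abutment in degree $i$.
\end{proof}

\end{document}
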